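\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\td}{td}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calX}{\mathcal{X}}

\title{An elementary proof of adjacency labelling\\ for proper minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dujmovi\'c, Gavoille, Joret, Micek, Morin and Wood proved that the $n$-vertex graphs in any proper minor-closed class have adjacency labels of $(1+o(1))\log_2 n$ bits. We give a short proof that uses neither the Graph Minor Structure Theorem, nor product structure, nor any earlier labelling scheme. It yields labels of $\log_2 n+O(\log\log n)$ bits, where the best previous lower order term was $O(\sqrt{\log n\log\log n})$, and hence induced-universal graphs with $n(\log n)^{O(1)}$ vertices. The same argument applies to every class of polynomial expansion.
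\end{abstract}

\section{Introduction}

Let $A$ be a function that takes two binary strings and returns $0$ or $1$. A \emph{labelling} of a graph $G$ for $A$ assigns a binary string $\ell(v)$ to each vertex $v$ so that, for all vertices $u$ and $v$,
\[
  A(\ell(u),\ell(v))=1 \quad\Longleftrightarrow\quad uv\in E(G).
\]
A graph class $\calG$ has an \emph{$f(n)$-bit adjacency labelling scheme} if there is a single $A$ for which, whatever the value of $n$, each $n$-vertex member of $\calG$ has a labelling by strings of at most $f(n)$ bits.

The \emph{minors} of $G$ are the graphs obtainable from it by deleting vertices, deleting edges and contracting edges. In particular, $K_t$ is a minor of $G$ if $G$ has $t$ disjoint vertex sets, each inducing a connected subgraph, with an edge between every two of them. A class is \emph{minor-closed} if it contains all minors of its members, and \emph{proper} if it omits some graph. The members of such a class are therefore $K_t$-minor-free for some fixed $t\ge2$.

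Dujmovi\'c, Gavoille, Joret, Micek, Morin and Wood~\cite{source} showed that $(1+o(1))\log n$ bits suffice for every proper minor-closed class. (Logarithms are binary throughout.) We give a short proof of their theorem in the following sharper form.

\begin{thm}\label{main}
For each proper minor-closed class $\calG$, there is an adjacency labelling scheme for $\calG$ with labels of $\log n+O(\log\log n)$ bits.
\end{thm}

Only the constant in the lower order term depends on $\calG$. The leading term cannot be improved if $\calG$ contains all paths, since the vertices of a long path have distinct neighbourhoods and so need distinct labels. As in~\cite{source}, the labellings are injective and can be computed in deterministic polynomial time.

Take all sufficiently short binary strings as vertices, and join two of them when $A$ returns $1$. This turns Theorem~\ref{main} into a statement about induced-universal graphs.

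\begin{cor}\label{universal}
If $\calG$ is a proper minor-closed class and $n\ge3$, then some graph on $n(\log n)^{O(1)}$ vertices contains an induced copy of each $n$-vertex member of $\calG$.
\end{cor}

\subsection{State of the Art}

The subject goes back to Kannan, Naor and Rudich~\cite{KNR} and Muller~\cite{Muller}. For trees, $\log n+O(1)$ bits suffice~\cite{ADK}. Gavoille and Labourel~\cite{GL} obtained $\log n+O(\log\log n)$ bits for graphs of bounded treewidth. Together with a theorem of DeVos et al.~\cite{DeVos}, this gave $(2+o(1))\log n$ bits for proper minor-closed classes.

Progress on planar graphs came from the product structure theorem~\cite{DJMMUW}. Bonamy, Gavoille and Pilipczuk~\cite{BGP} used it to reach $(4/3+o(1))\log n$ bits, and Dujmovi\'c et al.~\cite{DEGJMM} to reach $(1+o(1))\log n$ bits. The latter scheme maintains a slowly changing search tree along the rows of a product. Gawrychowski and Janczewski~\cite{GJ} simplified it using B-trees, and Rotbart~\cite{Rotbart} reduced its lower order term to $O(\log\log n)$.

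For general proper minor-closed classes, the proof in~\cite{source} starts from a product version of the Graph Minor Structure Theorem. It extends the planar scheme to a weighted scheme that labels cliques as well as vertices, and then combines such schemes along tree-decompositions. Its lower order term is $O((\log n)^{3/4})$. The full version~\cite{full} reworks both steps and also obtains universal graphs with $n^{1+o(1)}$ edges. By inserting better B-trees into the framework of~\cite{source}, Rotbart~\cite{Rotbart} obtained the lower order term $O(\sqrt{\log n\log\log n})$. All three of these proofs rest on the structure theorem.

\subsection{Setup and Proof Overview}

Graphs are finite and simple, and $[p]:=\{1,\dots,p\}$. We write $G-S$ and $G-F$ for the deletion of a vertex set $S$ and of an edge set $F$. The proof of Theorem~\ref{main} quotes just one result, which is classical and elementary.

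\begin{thm}[Mader~\cite{Mader}]\label{mader}
For every $t$ there is an integer $d\ge1$ such that every non-empty $K_t$-minor-free graph has a vertex of degree at most $d$.
\end{thm}

By repeatedly removing such a vertex and directing its remaining edges away from it, we can orient a $K_t$-minor-free graph $G$ with out-degrees at most $d$. It then suffices to give the vertices distinct \emph{names}, and to let each label reveal the names of the vertex and of its out-neighbours. To do so with about $\log n$ bits, we make adjacent vertices have nearly the same name. A name consists of a \emph{signature} of at most $L\approx\log n$ bits and a short tie-breaker.

\paragraph{One cut for each bit:}
For each position $j\in[L]$ we choose a set $F_j$ of edges such that $G-F_j$ has polylogarithmic treedepth. The signatures of the two ends of an edge may disagree in position $j$ only if the edge is in $F_j$. A typical edge lies in very few of these sets, so an out-neighbour is described cheaply by listing the disagreements. The decompositions of the graphs $G-F_j$ need not be nested or otherwise compatible. This freedom is the main source of the simplification.

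\paragraph{Weights:}
A vertex of weight $\omega(v)$ receives a signature of $\lfloor L-\log\omega(v)\rfloor$ bits. We choose the weights so that every connected subgraph of $G-F_j$ weighs at most a polylogarithmic factor more than its heaviest vertex. The heavy vertices have no $j$-th bit, and without them $G-F_j$ falls into light components. The tail of an edge that lies in many of the sets $F_j$ is also made heavy, so that its short signature pays for its long list of disagreements.

\paragraph{Choosing the bits:}
Each light component receives one bit. The Beck--Fiala theorem lets us choose these bits so that all the classes defined by the first $j-1$ bits are split almost evenly at once. In the end only polylogarithmically many vertices share a signature, so the tie-breaker takes $O(\log\log n)$ bits.

\paragraph{Sources of the ideas:}
The separator argument in Section~\ref{sec:sep} is that of Plotkin, Rao and Smith~\cite{PRS}, which builds on Alon, Seymour and Thomas~\cite{AST}. Dvo\v{r}\'ak~\cite{Dvorak} proved a version with vertex costs and related it to fractional treewidth-fragility; we merely adapt this to edge costs. Lemma~\ref{cuts} uses the standard multiplicative weights method, and the series in Lemma~\ref{weights} is familiar from Katz centrality and PageRank. Naming a vertex by a node of a binary tree and an index, with separator vertices near the root, goes back to~\cite{BCLR,GL}. Shortening a signature by passing weight to its vertex is done in~\cite{source}. The use of one cut per bit was suggested by the rebuilding of one tree level per row in~\cite{DEGJMM,GJ}. What is new, as far as we know, is the way in which Section~\ref{sec:scheme} builds signatures from unrelated cuts.

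\subsection{Paper Organization}

Section~\ref{sec:blocks} collects the standard tools, with proofs. Section~\ref{sec:scheme} constructs the labels and proves Theorem~\ref{main}. Section~\ref{sec:discussion} treats the running time and two extensions.

\section{Building blocks}\label{sec:blocks}

For a real-valued function $f$ and a subset $X$ of its domain, let $f(X):=\sum_{x\in X}f(x)$.

\subsection{Elimination Forests}

In a rooted forest, each vertex counts as its own ancestor and descendant. The \emph{depth} of the forest is the largest number of ancestors of a vertex. An \emph{elimination forest} of $G$ is a rooted forest on $V(G)$ in which, for each edge of $G$, one end is an ancestor of the other. The \emph{treedepth} $\td(G)$ is the least depth of an elimination forest of $G$. The treedepth of a disjoint union is the largest treedepth of its parts. Also $\td(G)\le|S|+\td(G-S)$, since $S$ can be placed on a path above an elimination forest of $G-S$.

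\begin{lem}\label{top}
Given an elimination forest of $G$, every connected subgraph $C$ of $G$ has a vertex that is an ancestor of all vertices of $C$.
\end{lem}

\begin{proof}
Let $u$ be a vertex of $C$ with the fewest ancestors. Let $xy$ be an edge of $C$ such that $x$ is a descendant of $u$. Since $y$ is an ancestor or a descendant of $x$, it is an ancestor or a descendant of $u$. By the choice of $u$, it is a descendant of $u$. The lemma follows because $C$ is connected.
\end{proof}

\subsection{Weight Functions}

\begin{lem}\label{weights}
Let $V$ be a finite set, let $k\ge1$, and for each $v\in V$ let $Z(v)$ be a set of at most $k$ elements of $V$. For every $\omega_0:V\to[1,\infty)$ there is a function $\omega\ge\omega_0$ on $V$ such that $\omega(V)\le2\omega_0(V)$ and
\[
  \omega(\{v: u\in Z(v)\})\le 2k\,\omega(u)\qquad\text{for every }u\in V.
\]
\end{lem}

\begin{proof}
For $i\ge0$, define $\omega_{i+1}(u):=\frac1{2k}\,\omega_i(\{v:u\in Z(v)\})$. Each $v$ contributes to at most $k$ of these sums, so $\omega_{i+1}(V)\le\omega_i(V)/2$. Hence $\omega:=\sum_{i\ge0}\omega_i$ converges, $\omega(V)\le2\omega_0(V)$, and
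\begin{equation}\label{eq:system}
  \omega(u)=\omega_0(u)+\tfrac1{2k}\,\omega(\{v:u\in Z(v)\})\qquad\text{for every }u\in V.
\end{equation}
This gives the two remaining inequalities.
\end{proof}

\subsection{Signed Sums}

\begin{lem}[Beck and Fiala~\cite{BF}]\label{signs}
Let $\beta>0$, and let $a_1,\dots,a_p\in\R^D$ be vectors of $\ell_1$-norm at most $\beta$. There is $x\in\{-1,1\}^p$ such that every coordinate of $\sum_i x_ia_i$ has absolute value at most $2\beta$.
\end{lem}

\begin{proof}
Start with $x=0$. Call an index $i$ \emph{free} if $|x_i|<1$, and call a coordinate $s$ \emph{large} if $\sum_{i\text{ free}}|a_i(s)|>\beta$. As long as some index is free, the bound on the norms shows that there are fewer large coordinates than free indices. So some non-zero $y\in\R^p$, supported on the free indices, has $\sum_i y_ia_i(s)=0$ for every large $s$. Move $x$ in the direction $y$ until another entry reaches $\pm1$. After at most $p$ moves, no index is free.

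Fix $s$. At the first moment when $s$ is not large, we still have $\sum_i x_ia_i(s)=0$. From then on, only the entries that are free at that moment change, each by at most $2$ in total. So the sum ends with absolute value at most $2\beta$.
\end{proof}

\subsection{Separators with Edge Costs}\label{sec:sep}

In this subsection $q$ and $L$ are positive integers, $G$ is a $K_t$-minor-free graph, and $c$ assigns a positive integer \emph{cost} to each edge of $G$. For a subgraph $H$, write $c(H):=c(E(H))$. We assume that $c(G)<2^L$.

\begin{lem}\label{ball}
Let $H$ be a connected subgraph of $G$ of diameter greater than $2qL$. There is a non-empty set $B\subseteq V(H)$ such that $c(H[B])\le c(H)/2$ and the edges of $H$ with exactly one end in $B$ have total cost at most $c(H[B])/q$.
\end{lem}

\begin{proof}
There are two disjoint balls of radius $qL$ in $H$. One of them, with centre $x$ say, induces a subgraph of cost at most $c(H)/2$. Let $H_i$ be the subgraph of $H$ induced by the ball of radius $i$ around $x$, and note that $c(H_1)\ge1$. Some $i\in[qL]$ satisfies $c(H_{i+1})\le(1+1/q)\,c(H_i)$, since otherwise $c(H_{qL+1})>(1+1/q)^{qL}\ge2^L$. Take $B:=V(H_i)$. The edges of $H$ leaving $B$ all lie in $E(H_{i+1})\setminus E(H_i)$.
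\end{proof}

\begin{lem}\label{separator}
There are $S\subseteq V(G)$ and $F\subseteq E(G)$ such that $|S|\le2t^2qL$, $c(F)\le c(G)/q$, and every component of $G-F-S$ has cost at most $c(G)/2$.
\end{lem}

\begin{proof}
We maintain an edge set $F$ and a family $\calX$ of disjoint vertex sets, both initially empty. Each member of $\calX$ has at most $2tqL$ vertices and induces a connected subgraph of $G$, and every two members are joined by an edge of $G$. Since $G$ is $K_t$-minor-free, $|\calX|\le t-1$. So the union $S$ of the members of $\calX$ always has at most $2t^2qL$ vertices.

Call a component of $G-F-S$ \emph{big} if its cost exceeds $c(G)/2$. There is at most one. While there is a big component $H$, perform the following round.

First discard from $\calX$ every set that has no neighbour, in $G$, in $V(H)$. Afterwards $H$ is still a component of $G-F-S$, and so it is still the only big one. Then do one of the following.
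\begin{itemize}
\item If $H$ has diameter at most $2qL$, pick $x\in V(H)$. For each $X\in\calX$, take a shortest path in $H$ from $x$ to a vertex with a neighbour in $X$. Add to $\calX$ the set consisting of $x$ and the vertices of these paths. It has at most $1+(t-1)2qL\le2tqL$ vertices, so the conditions on $\calX$ are preserved.
\item Otherwise, take $B$ from Lemma~\ref{ball} and add to $F$ the edges of $H$ with exactly one end in $B$. No component of $H[B]$ is big.
\end{itemize}
The next big component, if there is one, lies in $H$ and avoids the new member of $\calX$ or the set $B$, respectively. Hence there are at most $|V(G)|$ rounds, and the sets $B$ from different rounds are disjoint. Summing over those rounds gives $c(F)\le\sum_B c(G[B])/q\le c(G)/q$.
\end{proof}

\begin{cor}\label{cheap}
There is $F\subseteq E(G)$ with $c(F)\le L\,c(G)/q$ and $\td(G-F)\le1+2t^2qL^2$.
\end{cor}

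\begin{proof}
We show by induction on $i\in\{0,\dots,L\}$ that every subgraph $H$ with $c(H)<2^i$ has an edge set $F$ with $c(F)\le i\,c(H)/q$ and $\td(H-F)\le1+i\cdot2t^2qL$. If $i=0$, then $H$ has no edges. If $i\ge1$, apply Lemma~\ref{separator} to $H$ to obtain $S$ and $F_0$. Each component $C$ of $H-F_0-S$ has cost less than $2^{i-1}$, so induction gives an edge set $F_C$ for it. Let $F:=F_0\cup\bigcup_C F_C$. Then $c(F)\le c(H)/q+(i-1)c(H)/q$. Moreover, $H-F-S$ is the disjoint union of the graphs $C-F_C$, so $\td(H-F)\le|S|+1+(i-1)2t^2qL$, as required.
\end{proof}

\section{The Labelling Scheme -- Proof of Theorem~\ref{main}}\label{sec:scheme}

\subsection{One Cut for Each Bit}

\begin{lem}\label{cuts}
Let $L$ and $Q$ be positive integers, and let $G$ be a $K_t$-minor-free graph with $3|E(G)|<2^L$. There are $F_1,\dots,F_L\subseteq E(G)$ such that
\begin{enumerate}
\item[\rm(a)] $\td(G-F_j)\le3t^2QL^4$ for each $j\in[L]$; and
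\item[\rm(b)] $\sum_{e\in E(G)}Q^{m(e)}\le3|E(G)|$, where $m(e):=|\{j\in[L]:e\in F_j\}|$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with cost $c(e)=1$ on every edge. For $j=1,\dots,L$ in turn, let $F_j$ be given by Corollary~\ref{cheap} for the current costs and $q:=QL^2$, and then multiply the cost of each edge of $F_j$ by $Q$. Since $c(F_j)\le c(G)/(QL)$ before the multiplication, each step increases the total cost by a factor of at most $1+1/L$. The total cost therefore never exceeds $(1+1/L)^L|E(G)|\le3|E(G)|<2^L$, so the corollary applies at every step and gives~(a). The final cost of $e$ is $Q^{m(e)}$, which gives~(b).
\end{proof}

\subsection{Signatures}

The next lemma is the heart of the proof. For a weight function $\omega$ on $V(G)$ and a subgraph $C$, write $\omega(C):=\omega(V(C))$.

\begin{lem}\label{signatures}
Let $k$ and $L$ be positive integers, let $G$ be a graph, and let $F_1,\dots,F_L\subseteq E(G)$. Let $\omega:V(G)\to[1,\infty)$ satisfy $\omega(G)\le2^L$ and
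\begin{equation}\label{eq:light}
  \omega(C)\le2k\max_{u\in V(C)}\omega(u)
  \quad\text{for each $j\in[L]$ and each connected subgraph $C$ of $G-F_j$.}
\end{equation}
Then each vertex $v$ can be given a binary string $\sigma(v)$ of length $\lfloor L-\log\omega(v)\rfloor$ so that
\begin{enumerate}
\item[\rm(a)] if $uv\in E(G)$, and $\sigma(u)$ and $\sigma(v)$ both have a $j$-th bit, and these bits differ, then $uv\in F_j$; and
\item[\rm(b)] no string is given to more than $6kL$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
For $j\in\{0,\dots,L\}$, let $V_j:=\{v:\omega(v)\le2^{L-j}\}$ be the set of vertices whose strings are to have at least $j$ bits. We choose the bits one position at a time. Once the first $j$ positions are settled, let $W_s$, for $s\in\{0,1\}^j$, be the set of vertices in $V_j$ whose strings begin with $s$. We maintain the bound
\begin{equation}\label{eq:load}
  \omega(W_s)\le(1+2kj)\,2^{L-j}\qquad\text{for every }s\in\{0,1\}^j.
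\end{equation}
For $j=0$, this says that $\omega(G)\le2^L$.

Let $j\in[L]$ and suppose that the first $j-1$ positions are settled. To each component $C$ of $(G-F_j)[V_j]$ associate the vector $a_C$, indexed by $s\in\{0,1\}^{j-1}$, with entries
\[
  a_C(s):=\omega(V(C)\cap W_s).
\]
Its $\ell_1$-norm is $\omega(C)$, which is at most $\beta:=2k\cdot2^{L-j}$ by~\eqref{eq:light} and the definition of $V_j$. Choose signs $x_C$ for these vectors by Lemma~\ref{signs}. Give all vertices of $C$ the $j$-th bit $0$ if $x_C=1$, and the $j$-th bit $1$ if $x_C=-1$. An edge outside $F_j$ with both ends in $V_j$ lies within one component, so (a) holds in position $j$. For each $s\in\{0,1\}^{j-1}$,
\[
  |\omega(W_{s0})-\omega(W_{s1})|=\Bigl|\sum_C x_Ca_C(s)\Bigr|\le2\beta
  \qquad\text{and}\qquad
  \omega(W_{s0})+\omega(W_{s1})\le\omega(W_s).
\]
Hence each of $W_{s0}$ and $W_{s1}$ has weight at most
\[
  \tfrac12\omega(W_s)+\beta\le(1+2k(j-1))\,2^{L-j}+2k\cdot2^{L-j}=(1+2kj)\,2^{L-j},
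\]
which is~\eqref{eq:load}.

Finally, let $s$ be a string of length $j\le L$. Every vertex $v$ with $\sigma(v)=s$ lies in $W_s$ and has $\omega(v)>2^{L-j-1}$. By~\eqref{eq:load} there are at most $2(1+2kj)\le6kL$ such vertices, proving~(b).
\end{proof}

\subsection{Proof of Theorem~\ref{main} with Explicit Bounds}

Our labels are lists of binary strings, with integers written in binary. To turn a list into a single string, precede each entry $s$ by the binary expansion of $|s|$ with every digit doubled, followed by $01$. The list can then be recovered, and the entry $s$ costs $O(\log(|s|+2))$ extra bits.

\begin{lem}\label{labels}
There is a function $A$ with the following property. Let $t\ge2$ and $d,n\ge1$ be integers, and let $L:=\lceil\log(8dn)\rceil$. Let $G$ be an $n$-vertex $K_t$-minor-free graph, oriented with out-degrees at most $d$. Then $G$ has an injective labelling for $A$ in which each label has at most
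\[
  L+O(d\log t+d^2\log L)
\]
bits, where the implied constant is absolute.
\end{lem}

\begin{proof}
Write $N^+(v)$ for the set of out-neighbours of $v$, and put
\[
  b:=\lceil\log L\rceil,\qquad Q:=2^{bd},\qquad h:=3t^2QL^4,\qquad k:=d+Lh.
\]
Since $3|E(G)|\le3dn<2^L$, Lemma~\ref{cuts} gives sets $F_1,\dots,F_L$ and multiplicities $m(e)$. For each $j\in[L]$, fix an elimination forest $T_j$ of $G-F_j$ of depth at most $h$.

\paragraph{The weights:}
Let $Z(v)$ consist of $N^+(v)$ and the ancestors of $v$ in each of $T_1,\dots,T_L$, so that $|Z(v)|\le k$. Let
\[
  \omega_0(v):=1+\sum_{u\in N^+(v)}Q^{m(vu)}.
\]
By Lemma~\ref{cuts}(b), the total of these weights is at most $n+3dn\le4dn$. Lemma~\ref{weights} now gives $\omega\ge\omega_0$ with $\omega(G)\le8dn\le2^L$. For each $u\in N^+(v)$ we have $u\in Z(v)$, and therefore
\begin{equation}\label{eq:arc}
  Q^{m(vu)}\le\omega(v)\le2k\,\omega(u).
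\end{equation}
If $C$ is a connected subgraph of $G-F_j$, then by Lemma~\ref{top} some vertex $u$ of $C$ belongs to $Z(v)$ for every $v\in V(C)$. Thus $\omega(C)\le2k\,\omega(u)$, and~\eqref{eq:light} holds.

\paragraph{The names:}
Take the signatures $\sigma(v)$ from Lemma~\ref{signatures}. Among the vertices with any one signature, assign distinct numbers $r(v)\in[6kL]$. The \emph{name} of $v$ is $(\sigma(v),r(v))$. Distinct vertices have distinct names.

\paragraph{The labels:}
The label of $v$ lists $b$, $\sigma(v)$ and $r(v)$, followed by four entries for each $u\in N^+(v)$:
\begin{enumerate}
\item[(i)] the integer $|\sigma(u)|$;
\item[(ii)] a string $\Delta(v,u)$ listing the positions $j\le\min\{|\sigma(u)|,|\sigma(v)|\}$ in which $\sigma(u)$ and $\sigma(v)$ differ, with $j-1$ written in exactly $b$ bits;
\item[(iii)] the bits of $\sigma(u)$ beyond position $|\sigma(v)|$, if there are any;
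\item[(iv)] the integer $r(u)$.
\end{enumerate}
Each label contains the name of its vertex, so the labelling is injective.

\paragraph{Adjacency testing:}
The label of $v$ determines the name of each $u\in N^+(v)$. Indeed, cut $\sigma(v)$ down to the length~(i) if it is longer, flip the positions in~(ii), and append~(iii). The result is $\sigma(u)$, and (iv) is $r(u)$. Given two labels, $A$ returns $1$ exactly when the name of one vertex is among the names of the out-neighbours of the other. (On malformed input it returns $0$.) This test is correct because names are distinct, and it uses nothing besides the two labels.

\paragraph{Label length:}
By Lemma~\ref{signatures}(a) and the first inequality in~\eqref{eq:arc},
\[
  |\Delta(v,u)|\le b\,m(vu)=\tfrac1d\log Q^{m(vu)}\le\tfrac1d\log\omega(v).
\]
As $v$ has at most $d$ out-neighbours,
\[
  |\sigma(v)|+\sum_{u\in N^+(v)}|\Delta(v,u)|\le\bigl(L-\log\omega(v)\bigr)+\log\omega(v)=L.
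\]
By the second inequality in~\eqref{eq:arc}, $|\sigma(u)|-|\sigma(v)|\le1+\log(2k)$, which bounds the length of~(iii). The remaining entries are integers no larger than $6kL$. A label has at most $3+4d$ entries, so its length, including delimiters, is at most $L+O(d\log(kL))$. Since $Q\le(2L)^d$, we have $\log(kL)=O(\log t+d\log L)$, and the stated bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $t\ge2$ with $K_t\notin\calG$, and take $d$ from Theorem~\ref{mader}. Every graph in $\calG$ is $K_t$-minor-free and has an orientation with out-degrees at most $d$. Since $t$ and $d$ are constants, $L=\log n+O(1)$, and Lemma~\ref{labels} gives labels of $\log n+O(\log\log n)$ bits.
\end{proof}

\section{Discussion}\label{sec:discussion}

\paragraph{Constants and running time.}
In Theorem~\ref{mader} one can take $d=O(t\sqrt{\log t})$~\cite{Kostochka,Thomason}. For $n\ge\max\{t,4\}$, the labels of a $K_t$-minor-free graph therefore have $\log n+O(t^2\log t\,\log\log n)$ bits, with an absolute implied constant.

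For fixed $t$, the encoder runs in deterministic polynomial time. The cuts and elimination forests are found by breadth-first searches, with integer costs of size $O(n)$. The weights are the solution of the rational linear system~\eqref{eq:system}, which is non-singular because the column sums of the matrix applied to $\omega$ on the right are at most $1/2$. Each of the $L$ uses of Lemma~\ref{signs} solves at most $n$ linear systems with $O(n)$ equations. If each direction $y$ is taken to be an integer vector of polynomial bit length, then a move multiplies the common denominator of $x$ by one entry of $y$, so all numbers keep polynomial bit length.

\paragraph{Beyond minor-closed classes.}
A \emph{depth-$\rho$ minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $\rho$. A class has \emph{polynomial expansion} if, for some polynomial $p$ and all integers $\rho\ge0$, every depth-$\rho$ minor of a member has average degree at most $p(\rho)$. Dvo\v{r}\'ak and Norin~\cite{DN} showed that this holds for every subgraph-closed class with balanced separators of order $O(n^{1-\varepsilon})$, where $\varepsilon>0$ is fixed.

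\begin{thm}\label{expansion}
Every class of polynomial expansion has an adjacency labelling scheme with labels of $\log n+O(\log\log n)$ bits.
\end{thm}

\begin{proof}
Depth-$0$ minors are subgraphs, so there is an orientation with out-degrees at most $d:=\lceil p(0)\rceil+1$. The proof of Lemma~\ref{labels} uses the excluded minor only to get $|\calX|\le t-1$ in Lemma~\ref{separator}. The members of $\calX$ induce subgraphs of radius at most $\rho:=2qL=2QL^3$, so it is enough to exclude $K_t$ as a depth-$\rho$ minor. The number $\rho$ does not depend on $t$ and is polylogarithmic in $n$. We may thus take $t:=\lceil p(\rho)\rceil+2$, for which $\log t=O(\log\log n)$.
\end{proof}

\paragraph{Sparse universal graphs.}
Refining~\cite{DeVos}, Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK} derived the following from the Graph Minor Structure Theorem. For fixed $t$ and every $L\ge2$, the edges of a $K_t$-minor-free graph $G$ can be partitioned into sets $F_1,\dots,F_L$ such that each $G-F_j$ has treewidth $O(L)$. An $n$-vertex graph of treewidth $w\ge1$ has treedepth $O(w\log n)$~\cite{NO}. So these sets can replace those of Lemma~\ref{cuts} in the proof of Lemma~\ref{labels}, with $Q:=1$ and $h=O(L^2)$. Now $m(e)=1$ for every edge, each $\Delta(v,u)$ has at most $b$ bits, and a label consists of a signature and $O(\log\log n)$ further bits.

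Consider the graph that $A$ defines on the labels arising from the $n$-vertex members of the class. Each label points to at most $d$ names, and each name belongs to $(\log n)^{O(1)}$ labels. Hence, at the price of quoting~\cite{DHK}, the graph in Corollary~\ref{universal} can be taken to have $n(\log n)^{O(1)}$ edges as well. This sharpens the bound $n^{1+o(1)}$ of~\cite{full}.

\end{document}
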